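\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm,a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem*{defi}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\wto}{\rightharpoonup}

\title[Global guiding-center limit]{The strongly magnetized Relativistic Vlasov-Maxwell system\\
{\small Global guiding-center limit for large data}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\small\textbf{Abstract.}
We study dense and hot plasmas governed by the three-dimensional Relativistic Vlasov-Maxwell system in an external magnetic field $\eps^{-1}B_e(x)$ of arbitrary nonvanishing shape. We prove that the guiding-center system obtained at $\eps=0$ is globally solvable for large data. It describes the limits of all DiPerna-Lions solutions on every bounded time interval, with strong convergence of the fields. The initial distributions need only be bounded and compactly supported. In particular, the energy carried above some fixed momentum tends to zero. This cannot be improved to a bound on the support: arbitrarily small data can accelerate particles to arbitrarily large momenta in an arbitrarily short time. Near large gyrotropic data, on the other hand, the support stays uniformly bounded for arbitrarily long times.}

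\tableofcontents

\section{Main results}

Fix a smooth vector field $B_e$ on $\R^3$ such that $\nabla\cdot B_e=0$ and $\beta:=|B_e|>0$. Put $b:=B_e/\beta$. The field lines may be curved, closed or chaotic. Given a momentum $\xi\in\R^3$ and an electromagnetic field $F=(E,B)$, we write $\gamma:=(1+|\xi|^2)^{1/2}$, $v:=\xi/\gamma$, and
\[
F[v]:=E+v\times B,\qquad D_F:=\partial_t+v\cdot\nabla_x+F[v]\cdot\nabla_\xi,\qquad \Omega:=(v\times B_e)\cdot\nabla_\xi .
\]
For $\eps\in\,]0,1]$, the magnetized Relativistic Vlasov-Maxwell (RVM) system is
\begin{gather}
D_Ff+\eps^{-1}\Omega f=0,\qquad (\rho,j):=\int(1,v)\,f\,d\xi,\label{V}\\
\partial_tE-\nabla\times B=-j,\qquad \partial_tB+\nabla\times E=0.\label{M}
\end{gather}
We always assume that $\nabla\cdot B_0=0$. Gauss's law reads $\nabla\cdot E=\rho-\rho_i$, where the fixed ion density $\rho_i:=\rho(0)-\nabla\cdot E_0$ may be zero. The \emph{energy} is $\iint\gamma f\,dx\,d\xi+\frac12\|F\|_{L^2}^2$. It does not include the external field. Data are called \emph{smooth} when they belong to $C_c^\infty\times H^\infty$.

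\begin{defi}[Weak solutions]
A weak solution on $[0,T]$ has a bounded nonnegative distribution function and bounded energy. It satisfies the equations, the initial conditions and the law $\partial_t\rho+\nabla\cdot j=0$ in the sense of distributions. It is admissible when $f\le\|f_0\|_{L^\infty}$ and the energy never exceeds its initial value.
\end{defi}

We use the representatives which are weakly continuous in time. Smooth solutions are admissible. So are the global solutions given by the construction of \cite{DL,Re}, which is not affected by a prescribed smooth magnetic field.

Cheverry and Ibrahim \cite[Theorem on the uniform life-span]{CI} bounded the momentum support uniformly in $\eps$ for a \emph{short time}, and for data at distance $O(\eps)$ in $L^2$ from a \emph{well-prepared} approximate solution. We determine what remains of this control when either restriction, or both, is removed.

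\subsection{On the Cauchy problem for the guiding-center system}
Introduce the parallel momentum and the magnetic moment
\[
p:=\xi\cdot b,\qquad \mu:=\frac{|\xi\times b|^2}{2\beta},\qquad \Pi(x,\xi):=(x,p,\mu)\in\R^3\times\R\times[0,\infty[ .
\]
Let $\av{\cdot}$ denote the average over the rotations of $\xi$ around $b(x)$. Functions invariant under these rotations are called \emph{gyrotropic}. We identify them with functions of $(x,p,\mu)$. Then $\gamma=(1+p^2+2\mu\beta)^{1/2}$, and $d\xi$ becomes $d\sigma:=2\pi\beta\,dp\,d\mu$. With $w:=pb/\gamma$, the \emph{guiding-center system} consists of \eqref{M} and
\begin{equation}\label{GC}
\cD_EG:=\partial_tG+w\cdot\nabla_xG+\Bigl(E\cdot b-\frac\mu\gamma\,b\cdot\nabla\beta\Bigr)\partial_pG=0,\qquad(\rho,j):=\int(1,w)\,G\,d\sigma .
\end{equation}
The particles are tied to the field lines, while the waves propagate in all directions. Weak solutions are defined as above.

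\begin{theo}[Global solvability of the guiding-center system]\label{T1}
Let $G_0\ge0$ be bounded and compactly supported, and let $F_0\in H^2$.
\begin{itemize}
\item[a)] For every weak solution of \eqref{M}-\eqref{GC} on any interval $[0,T]$, the support of $G$ is compact, the field $F$ is bounded, and the energy is conserved. The bounds depend only on $T$, $B_e$, $\|G\|_{L^\infty}$, $\operatorname{supp}G_0$ and $\|F_0\|_{H^2}$.
\item[b)] If the data are smooth, there is a global smooth solution. It is the only weak solution.
\end{itemize}
\end{theo}

\subsection{Application: dense, hot and strongly magnetized plasmas}
Fix a compact set $\cQ\subset\R^6$ and $S>0$. We consider data such that
\begin{equation}\label{data}
0\le f_0^\eps\le S,\qquad\operatorname{supp}f_0^\eps\subset\cQ,\qquad F_0^\eps\to F_0\ \text{in }L^2,\qquad F_0\in H^2 .
\end{equation}
They may be large and ill-prepared, and $f^\eps_0$ may oscillate at any scale. For smooth solutions, $Z^\eps=(X,\Xi)(t,z)$ denotes the characteristic flow of \eqref{V}, and $Z$ that of \eqref{GC}. We set
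\[
\Delta^\eps(z):=\sup_{t\le T}\,\bigl|\Pi Z^\eps(t,z)-Z(t,\Pi z)\bigr| .
\]
This quantity controls in particular the variation of the magnetic moment of the particle $z$.

\begin{theo}[Global guiding-center limit]\label{T2}
Let $T>0$ be arbitrary. Let $(f^\eps,F^\eps)$ be admissible weak solutions of \eqref{V}-\eqref{M} on $[0,T]$, with data as in \eqref{data}.
\begin{itemize}
\item[a)] There is $P$, depending only on $T$, $B_e$, $S$, $\cQ$ and $\|F_0\|_{H^2}$, such that
\begin{equation}\label{tail}
\lim_{\eps\to0}\ \sup_{t\le T}\iint_{|\xi|>P}\gamma f^\eps\,dx\,d\xi=0 .
\end{equation}
\item[b)] Every sequence $\eps\to0$ has a subsequence along which
\begin{equation}\label{conv}
\av{f_0^\eps}\wto G_0,\qquad f^\eps\wto G\ \text{ in $L^\infty$ weak-$*$},\qquad\sup_{t\le T}\|F^\eps(t)-F(t)\|_{L^2}\to0,
\end{equation}
where $(G,F)$ is a weak solution of \eqref{M}-\eqref{GC} with data $(G_0,F_0)$.
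\item[c)] If $\av{f_0^\eps}\wto G_0$ and $(G_0,F_0)$ is smooth, the whole family converges. If moreover the solutions $(f^\eps,F^\eps)$ are smooth, then $\Delta^\eps\to0$ in measure on $\cQ$.
\end{itemize}
\end{theo}

Part c) covers every smooth datum independent of $\eps$, since $\av{f_0}$ is then smooth in $(x,p,\mu)$ by Whitney's theorem on even functions. For perturbations of the size allowed in \cite{CI}, we can follow every particle.

\begin{theo}[Uniform bounds for arbitrarily long times]\label{T3}
Let $(G,F)$ be a global smooth solution given by Theorem \ref{T1}. Assume \eqref{data}, with $f_0^\eps$ smooth, $F_0^\eps=F_0$ and $\|f_0^\eps-G_0\|_{L^2}=O(\eps)$. For every $T>0$, there are $P$, $C$ and $\eps_0>0$ such that, for $\eps\le\eps_0$, the smooth solution of \eqref{V}-\eqref{M} exists on $[0,T]$ and satisfies there
\[
\operatorname{supp}f^\eps(t)\subset\{|\xi|\le P\},\qquad\|f^\eps(t)-G(t)\|_{L^2}+\|F^\eps(t)-F(t)\|_{L^2}\le C\eps .
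\]
Moreover, $\Delta^\eps\to0$ uniformly on $\cQ$.
\end{theo}

No bound on the derivatives of $f_0^\eps$ is required. The next statement shows that, for general data, \eqref{tail} cannot be replaced by a bound on the support.

\begin{theo}[Cyclotron acceleration]\label{T4}
Let $B_e=e_3$ and $\cQ=\{|x|\le1,\ |\xi|\le7\}$. Let $S$, $T$ and $P$ be any positive numbers. For every small enough $\eps$, there is a smooth $f_0$ supported in $\cQ$, with $0\le f_0\le S$, such that the smooth solution with data $(f_0,0)$ satisfies $\operatorname{supp}f(t)\not\subset\{|\xi|\le P\}$ at some time $t\le T$.
\end{theo}

Thus the local momentum bound of \cite{CI} in the topology $L^\infty\times H^1\times H^1$ has no analogue which is uniform in the external field, even for small data and zero initial fields.

Some questions are not settled here. We give no rate in Theorem \ref{T2}, and no uniqueness in Theorem \ref{T1} when $G_0$ is only bounded. We also do not decide whether the support stays uniformly bounded for long times when the datum is smooth, ill-prepared and independent of $\eps$.

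\section{Detailed introduction}

\subsection{Historical background}
\subsubsection{The Cauchy problem}
Glassey and Strauss \cite{GS} showed that smooth solutions persist while the momenta are bounded; see also \cite{BGP}. Global weak solutions are due to DiPerna and Lions \cite{DL}. For large data, global regularity was obtained by Wang \cite{Wa} under cylindrical symmetry. It is the subject of the recent preprint \cite{OA} for one species without symmetry. These works concern fixed data of finite energy, whereas the applied field has here a local energy of order $\eps^{-2}$. By Theorem \ref{T4}, uniformity in $\eps$ is a separate problem. We do not use \cite{OA,Wa}.

\subsubsection{Large magnetic fields}
Uniform life-spans were established in \cite{CI0} for cold dilute plasmas, in \cite{CIP} for hot dilute plasmas, and in \cite{CI} for dense plasmas near well-prepared states. The stability of ill-prepared data is raised as an open problem in \cite{CIP}, in the dilute scaling. Wei and Yang \cite{WY} allow large fields globally in time, but with a very small density.

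The guiding-center limit is well understood when the fields are prescribed \cite{Bo2,FR}, and for the Vlasov-Poisson system \cite{FS,GSR}. With Maxwell's equations, Bostan \cite{Bo1} justified a drift model on a slower time scale by a modulated energy. Models such as \eqref{GC} are familiar in pulsar physics \cite{AB}. We know of no earlier global theory for \eqref{M}-\eqref{GC}, nor of an earlier derivation of it for large data and arbitrary times.

\subsection{The impact of cyclotron resonances}
When $B_e=0$, the symbol $\tau+k\cdot v$ does not vanish on the light cone $|\tau|=|k|$. This non-resonant smoothing \cite{BGP2} lies behind the Cauchy theory. In a strong field, the relevant relation becomes
\[
\tau+k\cdot w\in\frac{\beta}{\eps\gamma}\,\mathbb Z,
\]
which does meet the light cone. Ill-prepared plasmas can therefore emit waves of wavelength $\eps$. Theorem \ref{T2} says that these waves carry a vanishing energy. Theorem \ref{T4} says that, once focused, they can still accelerate a few particles without bound.

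\subsection{Previous approaches}
We rely on the representation of the fields in \cite{GS}, in the form given in \cite{BGP}, and on the smoothing effect of \cite{BGP2}. The integration of the field along a trajectory comes from Pallard \cite{Pa}. Its combination with an $L^2$ estimate of size $\eps$ is the method of \cite{CI}. Theorem \ref{T1} is close in spirit to the criterion of Luk and Strain \cite{LS}, which only asks a planar projection of the momenta to be bounded. Measuring the difference of two solutions by a displacement recalls Loeper's argument \cite{Lo}.

The usual averaging lemmas \cite{DL} are not available, because they treat $\eps^{-1}\Omega f$ as a source. Their conclusion is also false in the limit, since \eqref{GC} creates no regularity across the field lines.

\subsection{Plan of the text, and main ideas}
Section \ref{S3} collects the prerequisites. In Section \ref{S4}, we prove Theorem \ref{T1}. The momentum is one-dimensional in \eqref{GC}. As a result, the weight in front of $E$ in the representation formula is integrable without any bound on $p$. The curvature of the lines costs only $R\log R$ when $|p|\le R$.

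In Section \ref{S5}, we show that momentum averages are compact near the light cone, uniformly in $\eps$. The fields are compact away from it. Hence their products pass to the limit. In Section \ref{S6}, this gives Theorem \ref{T2}. Applied to the perturbation divided by $\eps$, it also shows that the singular term, bounded by $O(1)$ in \cite{CI}, is in fact $o(1)$. This gives Theorem \ref{T3}.

In Section \ref{S7}, a fixed point argument selects a datum whose radiation acts on one particle in a nearly optimal way. Hardy's inequality for analytic functions shows that the resulting momentum increment is unbounded.

\section{Prerequisites}\label{S3}

\subsection{Gyro-averages}
Let $R_\theta$ be the rotation of angle $\theta$ around $b$. Then $\Omega=-(\beta/\gamma)\partial_\theta$. If $h$ is smooth, so is
\[
\Omega^{-1}h:=-\frac{\gamma}{2\pi\beta}\int_0^{2\pi}\theta\,(h-\av h)(t,x,R_\theta\xi)\,d\theta,\qquad\text{and}\quad\Omega\,\Omega^{-1}h=h-\av h .
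\]
We have $\av{D_Fx}=w$ and $\av{D_F\gamma}=w\cdot E$. Since $\beta\,\nabla\cdot b=-b\cdot\nabla\beta$, we also have
\[
\av{D_Fp}=E\cdot b+\av{\xi\cdot(v\cdot\nabla)b}=E\cdot b+\frac{\mu\beta}\gamma\,\nabla\cdot b=E\cdot b-\frac\mu\gamma\,b\cdot\nabla\beta .
\]
Applying $\av{D_F\,\cdot}$ to $\gamma^2=1+p^2+2\mu\beta$ then gives $\av{D_F\mu}=0$. Hence
\begin{equation}\label{avg}
\av{D_F\phi}=\cD_E\phi\qquad\text{for every smooth }\phi(t,x,p,\mu).
\end{equation}
In particular $\cD_E$ is skew-symmetric, like $D_F$. In other words, it preserves $dx\,d\sigma$.

\subsection{A representation formula}
We treat both systems at once. Write $z=(x,m)$ and $dz=dx\,dm$, where $(m,dm,w)$ stands either for $(\xi,d\xi,v)$ or for $((p,\mu),d\sigma,pb/\gamma)$. The kinetic operator is $\cD=\partial_t+V\cdot\nabla_z$. The field $V$ preserves $dz$, has $x$-component $w$, and is affine in $F$ with smooth coefficients.

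In the rest of this section, all densities belong to $L^\infty_tL^2_z$ and are supported in a fixed compact set, on which $|w|\le c<1$. Constants may depend on this set and on $T$. We say that $H$, with initial value $H_0$, has \emph{acceleration} $a$ and \emph{source} $q$ when
\begin{equation}\label{acc}
\partial_t\int\phi(w)H\,dm+\nabla_x\cdot\int w\,\phi(w)H\,dm=\int\bigl(a\cdot\nabla\phi(w)+q\,\phi(w)\bigr)\,dm
\end{equation}
for all smooth $\phi$. If $\cD H=q$, this holds with $a=H\,\cD w$.

Let $Y=\delta(t-|x|)/(4\pi|x|)$ and $T_w=\partial_t+w\cdot\nabla_x$. We push $H$ forward to a measure in $(t,x,w)$, extended by zero to $t<0$. The symbol $\circledast$ means convolution in $(t,x)$ followed by integration in $w$. For a kernel $k(t,x,w)$ and with $r=|x-y|$, set
\begin{align*}
I[k,H](t,x)&:=(kY)\circledast H=\int_{r\le t}\int k(r,x-y,w)\,H(t-r,y,m)\,\frac{dm\,dy}{4\pi r},\\
I_0[k,H_0](t,x)&:=\frac1{4\pi t}\int_{r=t}\int k(t,x-y,w)\,H_0(y,m)\,dm\,dS(y).
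\end{align*}
Then \eqref{acc} gives
\begin{equation}\label{ibp}
T_w(kY)\circledast H=I[\nabla_wk,a]+I[k,q]+I_0[k,H_0].
\end{equation}
Lorentz invariance gives $(t\nabla_x+x\,\partial_t)Y=0$. Put $\partial_0=\partial_t$ and $\alpha=(t,-x)/(t-x\cdot w)$. Away from the origin, we get $\partial_iY=\alpha_iT_wY$. This yields the division identity of \cite{BGP},
\begin{equation}\label{div}
\partial_i(kY)=T_w(\alpha_ikY)+\bigl(\partial_ik-T_w(\alpha_ik)\bigr)Y,\qquad0\le i\le3 .
\end{equation}
It holds on $\R^4$ when $k$ vanishes near the origin. It also does when $k$ is homogeneous of degree $0$, because both sides are then homogeneous of degree $-3$. Define
\[
K:=\frac{x-tw}{t-x\cdot w},\qquad\cK:=(K,\,w\times K),\qquad\cK^1:=-T_w\cK=\frac{1-|w|^2}{t-x\cdot w}\,\cK .
\]
On the cone, with $n:=x/t$, we have $\cK=(K,n\times K)$. We then write $\cK=\cK(n,w)$.

\begin{lem}[Representation of the field]\label{rep}
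Under \eqref{acc}, the solution of \eqref{M} with $j=\int wH\,dm$ and zero data is
\[
F=I[\cK^1,H]+I[\nabla_w\cK,a]+F_{\rm in}+F_q,\qquad\|F_q(t)\|_{L^2}\lesssim\int_0^t\|q\|_{L^2}\,ds .
\]
The term $F_{\rm in}$ depends only on $H_0$. It has bounded $x$-derivatives when $H_0$ is smooth, and
\begin{equation}\label{Fin}
|F_{\rm in}(t,x)|\lesssim I_0[1,|H_0|](t,x)+\int_{r\le t}\int|H_0|\,\frac{dm\,dy}{r^2}.
\end{equation}
\end{lem}

\begin{proof}
Let $\rho=\int H\,dm$ and $\rho_q=\int_0^t\!\int q\,dm\,ds$, so that $\nabla\cdot E=\rho-\rho(0)-\rho_q$. After extension by zero to $t<0$, we have
\[
\Box E=-\nabla\rho-\partial_tj+\nabla\rho(0)+\nabla\rho_q,\qquad\Box B=\nabla\times j .
\]
By \eqref{div}, the contribution of $(\rho,j)$ is $\bigl(T_w(\cK Y)+\cK^1Y\bigr)\circledast H$. We expand it with \eqref{ibp}. The contribution of $\rho(0)$ is computed in the same way with $w=0$. Together with $I_0[\cK,H_0]$, it forms $F_{\rm in}$. There remains $F_q=I[\cK,q]+(\nabla Y*\rho_q,0)$. Minkowski's inequality bounds the first term, and the energy estimate for $\Box$ bounds the second.
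\end{proof}

\subsection{Three tools}
The first is the criterion of \cite{GS}. We include the proof because we need it for \eqref{GC}.

\begin{lem}[Continuation]\label{cont}
For either system, with $\eps$ fixed, smooth data generate a unique local smooth solution. As long as the time and the support remain bounded, all its Sobolev norms are controlled by these bounds and by Sobolev norms of the data. In particular, the solution can be continued.
\end{lem}

\begin{proof}
Let $H$ be $f$ or $G$. The usual $H^s$ estimates give local existence and reduce the claim to Lipschitz bounds. No boundary condition is needed at $\mu=0$, since $\mu$ is a parameter in \eqref{GC}.

We have $a=H\,\cD w=O(1+|F|)$. Lemma \ref{rep} and Gr\"onwall's lemma show that $F$ is bounded. Put $M(t)=\|\nabla F(t)\|_{L^\infty}$ and $N(t)=3+\sup_{s\le t}\|\nabla_zH(s)\|_{L^\infty}$. The transport equation gives $\log N\lesssim1+\int_0^tM$.

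By \eqref{M}, $|\cD a|\lesssim1+M$. Apply \eqref{div} and \eqref{ibp} to the kernel $\nabla_w\cK$ and the density $a$. This gives $|\nabla I[\nabla_w\cK,a]|\lesssim1+\int_0^tM$.

Next, split $\cK^1$ smoothly at $t\sim1/N$. In the inner part, let the derivative fall on $H$, $w$ and $dm$, which costs $O(1)$. In the outer part, use \eqref{div} and \eqref{ibp}. The worst kernel is $O(t^{-2})$, and it contributes $O(\log N)$. Thus $M\lesssim1+\int_0^tM$.
\end{proof}

The second tool is a version of the smoothing effect of \cite{BGP2}. The hat denotes here the Fourier transform in $x$.

\begin{lem}[Non-resonant smoothing]\label{nonres}
Assume that $\cD$ is smooth, and let $M=\int H\,dm$. With a constant depending also on $\sup|\cD w|$, we have
\[
\Bigl\|\int_0^te^{\pm is|k|}\,|k|\,\hat M(s,k)\,ds\Bigr\|_{L^2_k}\lesssim\sup_{s\le t}\|H(s)\|_{L^2}+\int_0^t\|\cD H\|_{L^2}\,ds .
\]
\end{lem}

\begin{proof}
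Let $\phi=e^{i(\pm s|k|-k\cdot x)}$ and $\chi=(\pm1-w\cdot k/|k|)^{-1}$. Then
\[
i|k|\,\phi H=\cD(\phi\chi H)-\phi\chi\,\cD H-\phi H\,\cD w\cdot\nabla_w\chi .
\]
Integrate in $(s,z)$. On $|w|\le c$, expand $\chi$ and $\nabla_w\chi$ in Fourier series in $w$, after a cutoff. The suprema in $k$ of the coefficients are summable. Plancherel's identity applies to each term.
\end{proof}

The third tool is the change of variables of \cite{Pa}. Let $X$ be a curve with $|\dot X|\le c<1$. Put $r=|X(t)-y|$, $n=(X(t)-y)/r$ and $s=t-r$. For fixed $y$, the map $t\mapsto s$ is increasing, and
\begin{equation}\label{pallard}
ds\,dy=(1-n\cdot\dot X(t))\,dt\,dy,\qquad|y-X(s)|\le2r .
\end{equation}
Likewise, $(t,n)\mapsto X(t)-tn$ is injective, with Jacobian $t^2(1-n\cdot\dot X)$.

\section{The control of the parallel momentum}\label{S4}

In this section $\cD=\cD_E$ and $w=pb/\gamma$. We estimate the weights of Lemma \ref{rep}, and then we prove Theorem \ref{T1}.

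\subsection{Bounds for the weights}

\begin{lem}\label{weights}
Fix a ball $\mathfrak B$ and $\mu_0>0$. There are $\tau_0>0$ and $C$ with the following property. Let $x\in\R^3$, $0<r\le\tau_0$ and $R\ge2$. On the set where $y=x-rn\in\mathfrak B$, $\mu\le\mu_0$ and $|p|\le2R$, we have
\[
r\,|\cK^1|+|\cD w\cdot\nabla_w\cK|\le C\,(W_0+|E|\,W_1),
\]
where $w$, $\cD w$ and $E$ are evaluated at $y$, and where the integrals over this set satisfy
\[
\iint W_0\,d\sigma\,dn\le CR\log R,\qquad\iint W_1\,d\sigma\,dn\le C .
\]
\end{lem}

\begin{proof}
Put $u=p/\gamma$, $d=1-n\cdot w$ and $\vartheta=|n\times b(y)|$. We have $\gamma\approx1+|p|$ and $1-u^2\approx\gamma^{-2}$. Also
\[
2d\ge1-u^2(n\cdot b)^2\ge\max(\vartheta^2,\gamma^{-2}),\qquad|n-w|^2\le2d .
\]
Hence $r|\cK^1|\lesssim\gamma^{-2}d^{-3/2}\lesssim d^{-1}$. Since $\cD\gamma=uE\cdot b$, we find
\[
\cD w=\Bigl(\frac{1-u^2}\gamma\,E\cdot b-\frac\mu{\gamma^2}\,b\cdot\nabla\beta\Bigr)b+u^2\,(b\cdot\nabla)b .
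\]
Let $\perp$ denote the projection orthogonal to $n$. Then
\begin{equation}\label{Kperp}
K=n-\frac{w^\perp}d,\qquad\zeta\cdot\nabla_wK=-\frac{\zeta^\perp}d-\frac{(n\cdot\zeta)\,w^\perp}{d^2}.
\end{equation}
Here $|w^\perp|\le\vartheta$. For $\zeta=b$, the last expression is $O(\vartheta d^{-2})$. For $\zeta=(b\cdot\nabla)b$, which is orthogonal to $b$, we have $|n\cdot\zeta|\lesssim\vartheta$, and the expression is $O(d^{-1})$. So we can take $W_0=d^{-1}$ and $W_1=\vartheta\gamma^{-3}d^{-2}$. These satisfy
\[
W_0\lesssim\frac1{\vartheta^2+R^{-2}},\qquad\int W_1\,dp\lesssim\int_\R\frac{\vartheta\,(1+|p|)\,dp}{(1+\vartheta^2(1+|p|)^2)^2}\lesssim\frac1\vartheta .
\]
It remains to integrate in $n$, on which $b(y)$ depends. For $\tau_0$ small, on any sphere which meets $\mathfrak B$, the maps $n\mapsto\pm b(x-rn)$ are $\frac12$-Lipschitz from $\mathbb S^2$ to itself. Let $n_\pm$ be their fixed points. Then $|n\mp b(y)|\ge|n-n_\pm|/2$, so that $\vartheta\gtrsim\min_\pm|n-n_\pm|$. Both bounds follow.
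\end{proof}

\subsection{Proof of Theorem \ref{T1} a)}
\subsubsection{The support in $x$ and $\mu$}
Since $|j|\le\rho$, the spatial support stays in a fixed ball $\mathfrak B$. Over any bounded range of $\mu$, splitting the integral at $|p|=R+\ell$ and optimizing in $\ell$ gives
\begin{equation}\label{interp}
\Bigl(\int_{|p|>R}G\,d\sigma\Bigr)^2\lesssim\int(|p|-R)_+\,G\,d\sigma,\qquad R\ge0 .
\end{equation}
Suppose that $\mu\le\mu_0$ on $\operatorname{supp}G_0$. Test \eqref{GC} with $\zeta(\mu)\chi(p/N)$, where $0\le\zeta\in C_c^\infty(]\mu_0,\infty[)$ and $\chi$ is a cutoff. By \eqref{interp} with $R=0$, the density $\int\zeta G\,d\sigma$ is bounded in $L^1\cap L^2$. The term containing $\chi'$ is therefore $O(1/N)$. Hence $\mu\le\mu_0$ on $\operatorname{supp}G$. Let $C_0$ be a bound for $\mu_0|\nabla\beta|$ on $\mathfrak B$.

\subsubsection{The support in $p$}
Assume that up to some time $t_1\ge0$ the field is bounded and $|p|\le R_1$ on $\operatorname{supp}G$, with $R_1\ge2$. This is true for $t_1=0$. We extend it up to $\min(T,t_1+\tau_0)$. Since $\tau_0$ is fixed, finitely many steps reach $T$.

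For a constant $C_1$ to be chosen, define $R$ and $A$ for $t\ge t_1$ by
\[
R'=C_0+A,\qquad R(t_1)=R_1,\qquad A(t)=C_1\Bigl(R\log R+\int_{t_1}^tA\,ds\Bigr).
\]
Gr\"onwall's lemma gives $A\lesssim R\log R$, so both functions stay finite. We show that they bound $|p|$ and $|F|$. The excesses are measured by
\[
F_+:=(|F|-A)_+,\qquad e(t):=\int_{t_1}^t\|F_+\|_{L^2}\,ds,\qquad Q(t):=\int(|p|-R)_+\,G\,dz .
\]
Let $\rho_+=\int_{|p|>R}G\,d\sigma$. Test \eqref{GC} with $\min(N,(|p|-R)_+)$. This is allowed because it differs from a constant by a Lipschitz function with compact support in $p$, and because the mass is conserved. Letting $N\to\infty$, we obtain
\[
Q(t)\le\int_{t_1}^t\!\int F_+\,\rho_+\,dx\,ds .
\]
Together with \eqref{interp}, this gives
\begin{equation}\label{Qe}
Q^{1/2}+\|\rho_+\|_{L^2}\lesssim e .
\end{equation}

Set $R=R_1$ for $t\le t_1$. Let $H=\chi(|p|-R)\,G$, where now $\chi=1$ on $]-\infty,1]$ and $\chi=0$ on $[2,\infty[$. Its source $q=G\,\cD[\chi(|p|-R)]$ is supported where $1\le|p|-R\le2$. Thus $\|q\|_{L^2}\lesssim Q^{1/2}+\|F_+\|_{L^2}$. The field $F$ is the sum of the free evolution of $F_0$, the field of $H$ given by Lemma \ref{rep}, and the field of $G-H$. We sort the resulting terms into three groups.
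\begin{itemize}
\item[-] The free evolution is bounded, because $H^2\subset L^\infty$. So are $F_{\rm in}$ and the parts of the integrals $I$ coming from times before $t_1$.
\item[-] For times after $t_1$, we have $r\le\tau_0$. We apply Lemma \ref{weights} with $|E|\le A+F_+$. The terms without $F_+$ are at most $C(R\log R+\int_{t_1}^tA)$.
\item[-] There remain the term with $F_+$, the term $F_q$, and the field of $G-H$, whose current is at most $\rho_+$. By Minkowski's inequality, the energy estimate for \eqref{M} and \eqref{Qe}, their $L^2$ norms are $O(e)$.
\end{itemize}
The constants in the first two groups do not depend on $C_1$. We fix $C_1$ so that these two groups add up to at most $A(t)$. Then $F_+$ is bounded by the third group, whose constants may depend on $R$ and $A$. Therefore $e'\lesssim e$, which gives $e=0$ and $Q=0$.

Finally, the support being compact, we can test \eqref{GC} with $\gamma$. Since $\cD\gamma=w\cdot E$ and $j\in L^\infty_tL^2_x$, the energy is conserved.\qed

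\subsection{Proof of Theorem \ref{T1} b)}
Part a) and Lemma \ref{cont} give a global smooth solution $(G,F)$, with operator $\cD=\partial_t+V\cdot\nabla$. Let $(\tilde G,\tilde F)$ be a weak solution with the same data. By a), it has compact support. Denote differences by $\delta$, and put $e(t)=\int_0^t\|\delta F\|_{L^2}\,ds$. We have
\[
\cD\,\delta G=\partial_ph,\qquad h:=-(\delta E\cdot b)\,\tilde G,\qquad\|h\|_{L^2}\lesssim e' .
\]
Define a displacement $U=(U_x,U_p)$ by
\[
\cD U=(U\cdot\nabla)V+(0,h),\qquad U(0)=0 .
\]
It is compactly supported, with $\|U\|_{L^2}\lesssim e$ and $\|\cD U\|_{L^2}\lesssim e+e'$. Let $\operatorname{Div}$ be the divergence associated with $dz$. The equation reads $\partial_tU+[V,U]=(0,h)$, and $\operatorname{Div}V=0$. Hence $\cD\operatorname{Div}U=\partial_ph$. Since $V$ is smooth, it follows that $\delta G=\operatorname{Div}U$. Consequently,
\[
\delta\rho=\nabla_x\cdot\int U_x\,d\sigma,\qquad\delta j=\sum_{i=1}^3\partial_{x_i}\int w\,U_{x_i}\,d\sigma-\int(U\cdot\nabla)w\,d\sigma .
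\]
We estimate $\delta F(t)$ in $L^2$ on the Fourier side. For $|k|\le1$, the energy estimate gives $O(e)$. For $|k|\ge1$, the longitudinal part has modulus $|\widehat{\delta\rho}|/|k|$, which is $O(e)$ in $L^2$. The transverse part is a combination, with bounded coefficients, of the integrals $\int_0^te^{\pm is|k|}\,\widehat{\delta j}\,ds$. These are $O(e)$ by Lemma \ref{nonres} with $H=wU_{x_i}$. Thus $e'\lesssim e$. We conclude that $\delta F=0$, $U=0$ and $\delta G=0$.\qed

\section{Compensated compactness in a strong magnetic field}\label{S5}

The next statement replaces the averaging lemma. As in \cite{Ge}, the point is that the two factors can only lose compactness in disjoint sets of frequencies.

\begin{prop}\label{CC}
Let $\mathcal O\subset\R^{1+3}$ be open. Let $g^\eps$, $h^\eps$ and $q^\eps$ be bounded in $L^2_{loc}(\mathcal O\times\R^3)$, with $g^\eps\wto g$ and
\begin{equation}\label{kin}
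(\partial_t+v\cdot\nabla_x+\eps^{-1}\Omega)\,g^\eps=\nabla_\xi\cdot h^\eps+q^\eps .
\end{equation}
Let $\varphi^\eps\wto\varphi$ in $L^2_{loc}(\mathcal O)$, with $\Box\varphi^\eps$ relatively compact in $H^{-2}_{loc}(\mathcal O)$. Then $\varphi^\eps g^\eps\to\varphi g$ in the sense of distributions on $\mathcal O\times\R^3$.
\end{prop}

\subsection{An approximate inverse}
In this subsection the momentum is called $\eta$, and $\Omega_0:=(v\times e_3)\cdot\nabla_\eta$. For $\kappa\in\R^3$ and $\Lambda\in\R$, let $H_{\kappa,\Lambda}:=i(1+\kappa\cdot v)+\Lambda\Omega_0$.

\begin{lem}\label{symbol}
Let $\psi\in C_c^\infty(\R^3)$ and $\delta>0$. There is a family $\Psi_{\kappa,\Lambda}\in C_c^\infty(\R^3)$, indexed by $|\kappa|\le1/\delta$ and $\Lambda\in\R$, which is bounded in $H^1$, measurable in $\kappa$, and such that $\|H_{\kappa,\Lambda}\Psi_{\kappa,\Lambda}-\psi\|_{L^2}\le\delta$.
\end{lem}

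\begin{proof}
By compactness, it suffices to work near one point $(\kappa_0,\Lambda_0)$ with $\Lambda_0\in[-\infty,+\infty]$.

Let $\Lambda_0$ be finite. If $\phi\in L^2$ is orthogonal to $H_{\kappa_0,\Lambda_0}C_c^\infty$, then $H_{\kappa_0,\Lambda_0}\phi=0$. When $\Lambda_0=0$, this forces $\phi=0$, since $1+\kappa_0\cdot v\ne0$ almost everywhere. When $\Lambda_0\ne0$, it is a linear differential equation on almost every circle around the axis $e_3$. A nonzero periodic solution exists only if $\gamma+\kappa_{0,3}\eta_3\in\Lambda_0\mathbb Z$. This set is negligible, because $\gamma$ is strictly increasing in $\eta_1^2+\eta_2^2$. So again $\phi=0$. The range is therefore dense, and a single $\Psi$ works near $(\kappa_0,\Lambda_0)$.

Let $\Lambda_0=\pm\infty$. Since $1+\kappa_{0,3}v_3\ne0$ almost everywhere, there is an axisymmetric $\Psi_0\in C_c^\infty$ such that $\phi:=\psi-i(1+\kappa_0\cdot v)\Psi_0$ satisfies $\|\av\phi\|_{L^2}\le\delta/2$. Take $\Psi=\Psi_0+\Lambda^{-1}\Omega_0^{-1}\phi$. Then
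\[
H_{\kappa,\Lambda}\Psi-\psi=-\av\phi+O\bigl(|\kappa-\kappa_0|+|\Lambda|^{-1}\bigr)\quad\text{in }L^2.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{CC}}
\subsubsection{Straightening the field}
Cutoffs in $(t,x,|\xi|)$ commute with $\Omega$. Multiplying $\varphi^\eps$ by a test function preserves the hypotheses. So we can assume that all functions are supported in a fixed compact set.

Since $\R^3$ is contractible, there is a smooth field of rotations $O(x)$ with $Oe_3=b$. Set $\xi=O(x)\eta$, and keep the name $g^\eps$ for $\beta g^\eps$ in the new variables. The derivatives of $O$ produce a divergence in $\eta$, which we put into $h^\eps$. We obtain
\[
\partial_t(\beta^{-1}g^\eps)+\nabla_x\cdot(\beta^{-1}Ov\,g^\eps)+\eps^{-1}\Omega_0g^\eps=\nabla_\eta\cdot h^\eps+q^\eps .
\]
The singular term no longer depends on $x$. Fix $\psi\in C_c^\infty(\R^3;\R)$, and let $M^\eps=\int\psi g^\eps\,d\eta$, with weak limit $M$. By density of tensor products, it is enough to show that $\int M^\eps\varphi^\eps\to\int M\varphi$.

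\subsubsection{Frequencies near the light cone}
Let $\tilde g$, $\tilde h$, $\tilde q$ and $\tilde M$ be the Fourier transforms in time, at the frequency $\tau$. We claim that, for $|\tau|\ge1$ and every $\delta>0$, uniformly in $\eps$,
\begin{equation}\label{resolvent}
\bigl\|\mathbf 1_{|D_x|\le2|\tau|}\tilde M\bigr\|_{L^2}\le\bigl(C\delta+C_\delta|\tau|^{-1/2}\bigr)\,\|(\tilde g,\tilde h,\tilde q)\|_{L^2}.
\end{equation}
The equation reads $-L^*\tilde g=\nabla_\eta\cdot\tilde h+\tilde q$, where $L=\beta^{-1}(i\tau+Ov\cdot\nabla_x)+\eps^{-1}\Omega_0$.

Take $\phi(x)$ of unit $L^2$ norm, with spectrum in $|k|\le2|\tau|$. Let $\sum\chi_l^2=1$ be a partition with bounded overlap, on balls of centers $x_l$ and radius $|\tau|^{-1/2}$, with $|\nabla\chi_l|\lesssim|\tau|^{1/2}$. Then $\sum\|\nabla(\chi_l\phi)\|^2\lesssim\tau^2$. Thus the functions $\phi_l:=\mathbf 1_{|D_x|\le|\tau|/\delta}(\chi_l\phi)$ satisfy $\sum\|\phi_l\|^2\le1$ and $\sum\|\chi_l\phi-\phi_l\|^2\lesssim\delta^2$.

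Let $L_l$ be the operator $L$ frozen at $x_l$. On the Fourier mode $k$, it acts as
\[
\frac\tau{\beta(x_l)}\,H_{\kappa,\Lambda},\qquad\kappa=\frac{O(x_l)^Tk}\tau,\qquad\Lambda=\frac{\beta(x_l)}{\eps\tau}.
\]
Define $\Theta_l(x,\eta)$ by $\hat\Theta_l=\Psi_{\kappa,\Lambda}\,\hat\phi_l$. By Lemma \ref{symbol},
\[
\Bigl\|\frac{\beta(x_l)}\tau L_l\Theta_l-\psi\phi_l\Bigr\|\le\delta\|\phi_l\|,\qquad\|\Theta_l\|+\|\nabla_\eta\Theta_l\|+\frac{\|\nabla_x\Theta_l\|}{|\tau|}\le C_\delta\|\phi_l\| .
\]
Summing over the balls which meet the support of $\tilde g$, we get
\[
(\tilde M,\phi)=\sum_l(\chi_l\tilde g,\psi\chi_l\phi)=\sum_l\frac{\beta(x_l)}\tau\,(\tilde g,\chi_lL_l\Theta_l)+O(\delta)\,\|\tilde g\| .
\]
In $\chi_lL_l\Theta_l-L(\chi_l\Theta_l)$, the terms in $\eps^{-1}$ cancel exactly. What remains is supported in the $l$-th ball and has norm at most $C_\delta|\tau|^{1/2}\|\phi_l\|$. Moreover
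\[
(\tilde g,L(\chi_l\Theta_l))=(\chi_l\tilde h,\nabla_\eta\Theta_l)-(\chi_l\tilde q,\Theta_l).
\]
The Cauchy-Schwarz inequality in $l$ gives \eqref{resolvent}.

\subsubsection{Conclusion}
We use Plancherel's identity in $(t,x)$. By \eqref{resolvent}, the $L^2$ norm of the transform of $M^\eps$ on $\{|k|\le2|\tau|,\ |\tau|\ge N\}$ tends to zero as $N\to\infty$, uniformly in $\eps$. The same holds for $\varphi^\eps$ on $\{|k|>2|\tau|,\ |k|\ge2N\}$, where $\Box$ is elliptic. The remaining frequencies form a bounded set. There, both transforms converge uniformly, because the supports are compact.\qed

\section{Application}\label{S6}

\subsection{The motion of one particle}
Let $(G,F)$ be a smooth solution of \eqref{M}-\eqref{GC}. Choose $P$ such that $(p^2+2\mu\beta)^{1/2}\le P-1$ along $Z(t,\Pi z)$, for all $t\le T$ and $z\in\cQ$. The following is the classical first step of averaging theory; compare with \cite{FR}.

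\begin{lem}\label{particle}
Consider a characteristic of \eqref{V} for a smooth field $F^\eps$, issued from $z\in\cQ$. If $|\Xi|\le P$ on $[0,t]$, then
\[
|\Pi Z^\eps(t,z)-Z(t,\Pi z)|\lesssim\eps+\int_0^t|F^\eps-F|(s,X(s))\,ds .
\]
In particular $|\Xi(t)|\le P-\frac12$ when the right hand side is small.
\end{lem}

\begin{proof}
Let $\Pi_1=\Omega^{-1}D_F\Pi$. Since $\Omega\Pi=0$, we have along the characteristic
\[
\frac d{dt}(\Pi-\eps\Pi_1)=\av{D_F\Pi}+O(\eps+|F^\eps-F|).
\]
By \eqref{avg}, $\av{D_F\Pi}$ is the vector field of \eqref{GC} evaluated at $\Pi$. We conclude by Gr\"onwall's lemma.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
The spatial supports stay in a fixed ball. Along a subsequence, $\av{f_0^\eps}\wto G_0$, $f^\eps\wto G$ and $F^\eps\wto F$. Multiplying \eqref{V} by $\eps$ gives $\Omega G=0$. The energy bound controls large momenta, so $\rho^\eps$ and $j^\eps$ converge weakly to the moments of $G$. Hence \eqref{M} and the conservation of charge pass to the limit.

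Since $f^\eps\le S$ and the energy is bounded, $\rho^\eps$ and $j^\eps$ are bounded in $L^\infty_tL^{4/3}_x\subset L^2_tH^{-3/4}_x$. They are thus relatively compact in $H^{-1}_{loc}$. Now
\[
\Box E^\eps=-\nabla\bigl(\rho^\eps-\rho^\eps(0)+\nabla\cdot E_0^\eps\bigr)-\partial_tj^\eps,\qquad\Box B^\eps=\nabla\times j^\eps .
\]
With \eqref{data}, this shows that $\Box F^\eps$ is relatively compact in $H^{-2}_{loc}$. Proposition \ref{CC} applies with $h^\eps=-F^\eps[v]f^\eps$. It gives $F^\eps f^\eps\wto FG$, and the convergence is weak in $L^2$ on bounded sets.

Test \eqref{V} with a compactly supported function $\phi(t,x,p,\mu)$. The singular term disappears, and the others converge. By \eqref{avg}, $(G,F)$ is a weak solution of \eqref{M}-\eqref{GC}. By Theorem \ref{T1} a), it conserves the energy, and it is supported in $|\xi|\le P-1$ for some $P$ as in the statement.

Let $t_\eps\to t$, and let $0\le\chi(|\xi|)\le1$ be a cutoff equal to $1$ for $|\xi|\le P-1$ and to $0$ for $|\xi|\ge P$. When tested against fixed functions, $F^\eps$ and $\av{f^\eps}$ are equicontinuous in time. Hence $F^\eps(t_\eps)\wto F(t)$ and $\iint\chi\gamma f^\eps(t_\eps)\to\iint\gamma G(t)$. The initial energies converge, since $\gamma$ is gyrotropic. Admissibility and the conservation of the limit energy then give
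\[
\limsup_{\eps\to0}\Bigl(\iint(1-\chi)\,\gamma f^\eps(t_\eps)+\frac12\|F^\eps(t_\eps)-F(t)\|_{L^2}^2\Bigr)\le0 .
\]
As $F\in C([0,T];L^2)$, this proves b). It also proves a), because $P$ does not depend on the subsequence.

The first claim of c) follows from Theorem \ref{T1} b). For the second, take $P$ as in Lemma \ref{particle}. By Liouville's theorem,
\begin{equation}\label{liou}
\int\!\!\int_0^T|F^\eps-F|^2(t,X(t,z))\,\mathbf 1_{|\Xi(t,z)|\le P}\,dt\,dz\lesssim P^3\int_0^T\|F^\eps-F\|_{L^2}^2\,dt\to0 .
\end{equation}
It remains to apply Lemma \ref{particle} up to the first time at which $|\Xi|=P$.\qed

\subsection{Proof of Theorem \ref{T3}}
Take $P$ as in Lemma \ref{particle}. Let $T_\eps\le T$ be the largest time up to which the solution is smooth and $|\Xi|\le P$ on all the characteristics issued from $\cQ$. Put $\delta f=f^\eps-G$ and $\delta F=F^\eps-F$. We will prove that
\begin{equation}\label{goal}
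\sup_{z\in\cQ}\int_0^{T_\eps}|\delta F(t,X(t,z))|\,dt\to0 .
\end{equation}
By Lemmas \ref{particle} and \ref{cont}, this implies that $T_\eps=T$ for small $\eps$, and that $\Delta^\eps\to0$ uniformly.

\subsubsection{The equations for the perturbation}
By \eqref{avg}, $\av{D_FG}=0$. Let $f_1=-\Omega^{-1}D_FG$, and write $f^\eps=G+\eps f_1+\eps g^\eps$. Then
\[
(D_{F^\eps}+\eps^{-1}\Omega)\,g^\eps=-D_Ff_1-\eps^{-1}\delta F[v]\cdot\nabla_\xi(G+\eps f_1).
\]
The field $\delta F$ solves \eqref{M} with the current $\int v\,\delta f\,d\xi$ and zero data. The $L^2$ energy estimate gives
\begin{equation}\label{L2}
\|g^\eps\|_{L^2}+\eps^{-1}\|\delta F\|_{L^2}\lesssim1\quad\text{on }[0,T_\eps].
\end{equation}
This is the bound stated in the theorem. The equation for $g^\eps$ also has the form \eqref{kin}, with the $L^2$-bounded terms $h^\eps=-F[v]g^\eps-\eps^{-1}\delta F[v]f^\eps$ and $q^\eps=-D_Ff_1$. Finally, $\delta f$ satisfies \eqref{acc} with no source and with
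\[
a=\nabla_\xi v\,\bigl(\delta F[v]f^\eps+F[v]\,\delta f\bigr)+(\Omega v)\,g^\eps .
\]

\subsubsection{The regular terms}
Take any sequence of characteristics $X^\eps$ issued from $\cQ$, and integrate the formula of Lemma \ref{rep} along them. Since $\delta f$ is bounded, \eqref{L2} gives $\|\delta f\|_{L^4}\lesssim\eps^{1/2}$. By \eqref{pallard} and H\"older's inequality,
\[
\int_0^{T_\eps}|I[\cK^1,\delta f](t,X^\eps(t))|\,dt\lesssim\iiint\frac{|\delta f(s,y,\xi)|}{|y-X^\eps(s)|^2}\,d\xi\,dy\,ds\lesssim\eps^{1/2}.
\]
The second term of \eqref{Fin} is estimated in the same way. The first term of \eqref{Fin} and the first part of $a$ lead to the weight $|y-X^\eps(s)|^{-1}\in L^2_{loc}$. By \eqref{L2}, they contribute $O(\eps)$.

\subsubsection{The singular term}
There remains $\int_0^{T_\eps}|I[\nabla_w\cK,(\Omega v)g^\eps](t,X^\eps(t))|\,dt$. Write the modulus as a scalar product with a unit vector $e^\eps(t)\in\R^6$. Outside $[0,T_\eps]$, extend $e^\eps$ and $g^\eps$ by zero, and $X^\eps$ by constants. By \eqref{pallard}, the integral equals
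\begin{equation}\label{sing}
\iiint\varphi^\eps(s,y)\cdot\Omega[\cK(n^\eps,v)]\ g^\eps(s,y,\xi)\,d\xi\,dy\,ds,\qquad\varphi^\eps:=\frac{e^\eps(t)}{4\pi r\,(1-n^\eps\cdot\dot X^\eps(t))},
\end{equation}
where $t$, $r$ and $n^\eps$ are functions of $(s,y)$.

The function $\varphi^\eps$ is the advanced solution of $\Box\varphi^\eps=e^\eps(s)\,\delta_{X^\eps(s)}$. The right hand side is bounded in $L^2_sH^{-7/4}_y$, hence relatively compact in $H^{-2}_{loc}$. Also $|\varphi^\eps|\lesssim|y-X^\eps(s)|^{-1}$, so $\varphi^\eps$ is bounded in $L^{5/2}_{loc}$.

Extract a subsequence such that $T_\eps\to T_*$, $X^\eps$ converges uniformly, $\varphi^\eps\wto\varphi$ and $g^\eps\wto g$. Then $n^\eps\to n$ almost everywhere, and $\Omega g=0$ by \eqref{kin}. The products $\varphi^\eps g^\eps$ are bounded in $L^{10/9}$. By Proposition \ref{CC} on $]0,T_*[\,\times\R^3$, they converge weakly in this space to $\varphi g$. The factor $\Omega[\cK(n^\eps,v)]$ converges strongly in $L^{10}_{loc}$. So \eqref{sing} tends to
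\[
\iint\varphi\cdot\Bigl(\int\Omega[\cK(n,v)]\,g\,d\xi\Bigr)dy\,ds,
\]
which is zero because $g$ is gyrotropic. This proves \eqref{goal}.\qed

\section{Acceleration by cyclotron radiation}\label{S7}

In this section $B_e=e_3$. We first study the action of freely gyrating particles, the \emph{emitters}, on a distant particle, the \emph{receiver}. Then we prove Theorem \ref{T4}.

\subsection{A logarithmic divergence}\label{model}
Fix $P$ and $t_0>0$. A receiver is a curve $(x_*,\xi_*)(s)$, $0\le s\le L$, which lies in the horizontal plane, together with a horizontal unit vector $\ell(s)$. We require
\begin{equation}\label{receiver}
x_*(0)=0,\quad\dot x_*=v_*,\quad|\xi_*|\le P,\quad|\dot\xi_*-v_*\times e_3|\le\kappa,\quad\dot\ell=\gamma_*^{-1}\,\ell\times e_3 .
\end{equation}
An emitter is a point $(y,\xi)$ of
\[
\cA:=\{t_0/3\le|y|\le2t_0/3,\ |\xi|\le5\},\qquad n:=-y/|y|,\qquad d\nu:=(1-n\cdot v)\,d\xi\,dy .
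\]
Let $x(\varsigma)$ be the helix described in the field $e_3$ by a particle starting from $(0,\xi)$. We parametrize it by $u=\varsigma-n\cdot x(\varsigma)$. Define
\begin{equation}\label{cF}
\cF(n,\xi):=\frac{\Omega[\cK(n,v)]}{4\pi\,(1-n\cdot v)}.
\end{equation}
By \eqref{Kperp}, along the helix we have $\cF=(\cE,n\times\cE)$, where $\cE(u)=-(4\pi)^{-1}d^2x^\perp/du^2$. The action of the emitter on the receiver is
\[
W^0(y,\xi):=\frac1{|y|}\int_0^L\ell\cdot\bigl(\cE+v_*\times(n\times\cE)\bigr)\,ds=\frac1{|y|}\int_\R\cE(u)\cdot\Gamma(u)\,du .
\]
In the first integral, $\cE$ is evaluated at $u=s-n\cdot x_*(s)$. This variable runs over an interval $[0,u_L]$ with $u_L\gtrsim L$, and
\[
\Gamma:=\ell+\frac{(\ell\cdot n)\,v_*}{1-n\cdot v_*}\quad\text{on }[0,u_L],\qquad\Gamma:=0\quad\text{elsewhere}.
\]

\begin{lem}\label{hardy}
There is $\kappa>0$, depending only on $P$, and there are $c,C>0$, depending only on $P$ and $t_0$, such that every receiver satisfies $\int_\cA(W^0)_+\,d\nu\ge c\log L-C$.
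\end{lem}

\begin{proof}
\emph{a) Reduction to one harmonic.}
The function $\cE$ has mean zero and period $2\pi(\gamma-n_3\xi_3)$. Changing the gyrophase of $\xi$ translates it by some $u_0$, and $(1-n\cdot v)\,d\xi=du_0\,d\gamma\,d\xi_3$. So $W^0$ is a periodic function of $u_0$ with mean zero. The mean of $(W^0)_+$ is then half the mean of $|W^0|$, which dominates every Fourier coefficient.

We use the second harmonic, whose frequency is $\omega=2/(\gamma-n_3\xi_3)$. Let $\mathbf c(n,\xi_3,\omega)\in\mathbb C^3$ be its coefficient in $\cE$, for a fixed gyrophase. We restrict to $|n-e_1|+|\xi_3|\le\kappa$ and $\omega\in[\frac25,\frac43]$. For small $\kappa$, these emitters have $|\xi|\le5$, and $\mathbf c$ is smooth. Let $\zeta\in C_c^\infty(]\frac25,\frac43[)$ be a cutoff equal to $1$ on $[\frac12,1]$. Then
\begin{equation}\label{red}
\int_\cA(W^0)_+\,d\nu\gtrsim\iint_{|n-e_1|+|\xi_3|\le\kappa}\|\Phi\|_{L^1}\,dn\,d\xi_3,\qquad\Phi(\omega):=\zeta\,\mathbf c\cdot\int e^{i\omega u}\,\Gamma(u)\,du .
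\end{equation}
Let $N(u)=(2\pi)^{-1}\int e^{-i\omega u}\Phi\,d\omega$. This is the convolution of the bounded function $\Gamma$ with a kernel which stays bounded in the Schwartz class. In particular $|N(u)|\lesssim(1+|u|)^{-2}$ for $u<0$.

\emph{b) The receiver is always resonant.}
We claim that, for $\kappa$ small and $R=1/\kappa$,
\begin{equation}\label{nonvan}
\int_u^{u+R}|N|\ge\kappa\qquad\text{whenever }[u-R,u+2R]\subset[0,u_L].
\end{equation}
Otherwise, let $\kappa\to0$, translate $u$ to $0$, and apply Ascoli's theorem. In the limit $n=e_1$, $\xi_3=0$, the receiver gyrates freely for all times, and $N=0$ on $[0,\infty[$. With $\theta=s/\gamma_*+\text{const}$, some $\lambda\in[0,1[$ and some constant $\alpha$, we can write
\[
v_*=\lambda\,(\cos\theta,-\sin\theta,0),\quad\ell=(\cos(\theta+\alpha),-\sin(\theta+\alpha),0),\quad u=\gamma_*(\theta-\lambda\sin\theta)+\text{const}.
\]
Thus $\Gamma=\sum_l\Gamma_l\,e^{-ilu/\gamma_*}$ is periodic, and so is $N$. Take $l=\lfloor\gamma_*\rfloor$, so that $\zeta(l/\gamma_*)=1$. The corresponding coefficient of $N$ is $\mathbf c(e_1,0,l/\gamma_*)\cdot\Gamma_l$, and it must vanish.

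Now $\Gamma\cdot e_2\,du=\gamma_*(\lambda\sin\alpha-\sin(\theta+\alpha))\,d\theta$. By Bessel's integral, up to a factor of modulus one,
\[
\Gamma_l\cdot e_2=i\cos\alpha\ J_l'(l\lambda)+\sin\alpha\ (\lambda^{-1}-\lambda)\,J_l(l\lambda).
\]
The functions $J_l$ and $J_l'$ are positive on $]0,l[$, see \cite[\S15.3]{Wat}. So this number is not zero when $\lambda>0$. When $\lambda=0$, we have $l=1$, and its modulus is $\frac12$. The same computation for the emitter, whose speed $\lambda'$ lies in $]0,1[$, shows that $\mathbf c$ is a nonzero multiple of $\lambda'J_2'(2\lambda')\,e_2$. This contradiction proves \eqref{nonvan}.

\emph{c) Hardy's inequality.}
From \eqref{nonvan}, we get $\int_0^\infty|N|\,du/(1+u)\ge c\log L-C$. Hardy's inequality \cite[Chapter 3]{Du} states that, when $\sum_{l\ge0}a_le^{il\omega}$ is the Fourier series of an integrable function,
\[
\sum_{l\ge0}\frac{|a_l|}{l+1}\le\frac12\int_0^{2\pi}\Bigl|\sum_{l\ge0}a_le^{il\omega}\Bigr|\,d\omega .
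\]
For $u\in[0,1]$, the numbers $a_l=N(u+l)$, $l\in\mathbb Z$, are the Fourier coefficients of $e^{-i\omega u}\Phi$ on $[0,2\pi]$. By a), $\sum_{l<0}|a_l|\le C$. Applying the inequality and integrating in $u$, we obtain $\|\Phi\|_{L^1}\ge c\log L-C$. It remains to use \eqref{red}.
\end{proof}

\subsection{Proof of Theorem \ref{T4}}
We may assume that $P\ge7$, that $T\le\frac12$, and that $S$ is small in terms of $P$. Put $t_0=T/2$. The large number $L$ is fixed until the last step.

Let $\cS$ be the convex set of smooth functions $0\le f_0\le S$ which are positive inside $\cQ$, zero outside, and even under $(x_3,\xi_3)\mapsto(-x_3,-\xi_3)$. Suppose that the theorem fails along a sequence $\eps\to0$. By Lemma \ref{cont}, every $f_0\in\cS$ then generates a smooth solution on $[0,T]$, with $|\Xi(t,z)|\le P$ for $z\in\cQ$. The energy identity, Lemma \ref{rep} and Gr\"onwall's lemma give
\begin{equation}\label{crude}
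\|F(t)\|_{L^2}\lesssim1,\qquad\|F(t)\|_{L^\infty}\le C_P\,S/\eps .
\end{equation}

\subsubsection{The momentum increment}
Let $(X_*,\Xi_*)$ be the characteristic issued from $(0,0)$. By symmetry it is horizontal. Let $\ell$ solve $\dot\ell=(\eps\gamma_*)^{-1}\ell\times e_3$ with $\ell(t_0)=e_1$. Then $\frac d{dt}(\ell\cdot\Xi_*)=\ell\cdot F[v_*]$. With $J=[t_0,t_0+L\eps]$, it follows that
\begin{equation}\label{incr}
\int_J\ell\cdot F[v_*](t,X_*(t))\,dt\le2P .
\end{equation}
Insert Lemma \ref{rep}, with $a=(\nabla_\xi v\,F[v]+\eps^{-1}\Omega v)f$. The terms $F_{\rm in}$ and $I[\cK^1,f]$ are bounded, so they contribute $O(L\eps)$. By the Cauchy-Schwarz inequality, \eqref{pallard} and \eqref{crude}, the first part of $a$ contributes $O((L\eps)^{1/2})$.

For the last part, we label the particles by their initial point $z$. The flow maps $dz$ to the flux measure $(1-n\cdot v)\,d\xi\,dy$ on a backward light cone. Hence \eqref{incr} becomes
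\begin{equation}\label{incr2}
\int_\cQ f_0\,W[f_0]\,dz\le2P+o(1),\qquad W[f_0](z):=\frac1\eps\int_J\ell(t)\cdot\cF(n,\Xi)[v_*(t)]\,\frac{dt}r .
\end{equation}
Here $\cF$ is given by \eqref{cF}. The values $r$, $n$ and $\Xi$ are taken where the characteristic issued from $z$ crosses the backward cone of $(t,X_*(t))$. The integrand is zero if there is no crossing. The term $o(1)$ is uniform on $\cS$.

\subsubsection{The choice of the datum}
Fix $\eps$. We claim that $W[\cS]$ is relatively compact in $L^1(\cQ)$. By \eqref{crude}, Gauss's law and Lemma \ref{nonres} with $H=vf$, the fields are bounded in $L^\infty\cap L^\infty_tH^1_x$. We use the following theorem of Crippa and De Lellis \cite{CDL}. If vector fields are bounded in $L^\infty\cap L^1_tW^{1,2}$, and if their flows have uniformly bounded compression, then these flows are relatively compact in $L^1_{loc}$. It applies here after a fixed cutoff in phase space.

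The trajectories are also uniformly Lipschitz in $t$. So, from any sequence in $\cS$, we can extract one along which $(X_*,\Xi_*,\ell)$ and almost all characteristics converge uniformly in $t$. The part $r\le r_0$ of $W$ is $O(Lr_0^2)$ in $L^1$. Dominated convergence applies to the rest. This proves the claim.

Each $W[f_0]$ is even under the reflection. Thus $\sup_{f'\in\cS}\int f'W[f_0]=S\int_\cQ W[f_0]_+$. By compactness, there are finitely many elements of $\cS$ among which this supremum is reached up to $1$, whatever $f_0\in\cS$. Let $\mathcal C$ be their convex hull, equipped with the $L^2$ scalar product. The map $W$ is continuous on $\mathcal C$. Indeed, Lemma \ref{cont} and the $L^2$ estimate for differences show that the fields depend continuously on $f_0\in\mathcal C$ in $C^1$.

We now argue as Hartman and Stampacchia \cite{HS}. Represent the linear form $\int\cdot\,W[f_0]$ by a vector of the span of $\mathcal C$, add this vector to $f_0$, and project onto $\mathcal C$. By Brouwer's theorem, this map has a fixed point $f_0^\eps$. With $W^\eps=W[f_0^\eps]$, it satisfies $\int(f'-f_0^\eps)W^\eps\le0$ for all $f'\in\mathcal C$. By \eqref{incr2}, for small $\eps$,
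\begin{equation}\label{upper}
S\int_\cQ(W^\eps)_+\,dz\le2P+2 .
\end{equation}

\subsubsection{Most emitters gyrate freely}
Let $(f^\eps,F^\eps)$ be the solutions issued from these data. By Theorem \ref{T2}, along a subsequence, $F^\eps\to F$ in $L^2$. The limit $(G,F)$ solves \eqref{M}-\eqref{GC}, with $G\le S$, $|\xi|\le P$ on $\operatorname{supp}G$, and $F(0)=0$. The field $F$ is bounded by Theorem \ref{T1}. Lemma \ref{rep} and Gr\"onwall's lemma then give $|F|\le C_PS\le1$.

For $(y,\xi)\in\cA$, consider the characteristic which passes through $(X_*(t_0)+y,\xi)$ at the time $t_0-|y|$. Let $z^\eps(y,\xi)$ be its initial point. The map $z^\eps$ is injective and sends $d\nu$ to $dz$. The initial position has norm at most $2t_0\le\frac12$. So $z^\eps\notin\cQ$ only if the initial momentum exceeds $7$. Since $|\dot\gamma|\le|F^\eps|$ and $\sqrt{50}-\sqrt{26}>T+1$, this requires
\[
\int_0^T|F^\eps-F|(t,X)\,\mathbf 1_{|\Xi|\le7}\,dt\ge1 .
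\]
By \eqref{liou}, this happens only on a set of measure $o(1)$.

Next, Liouville's theorem and \eqref{crude} give $\int_\cQ\int_0^T|F^\eps(t,X)|^2\,dt\,dz\lesssim1$. Outside another set of measure $o(1)$, the inner integral is at most $\eps^{-1/2}$. The integral of $|F^\eps(t,X)|$ over any interval of length $O(L\eps)$ is then $o(1)$.

Call $\cA^\eps$ the remaining set of emitters. Uniformly on $\cA^\eps$, at the times $t_0-|y|+\eps\varsigma$ with $\varsigma=O(L)$, the momentum differs by $o(1)$ from that of the helix of Subsection \ref{model}. The position is $X_*(t_0)+y+\eps x(\varsigma)+o(\eps)$.

\subsubsection{Conclusion}
Put $t=t_0+\eps s$ and $x_*(s)=\eps^{-1}(X_*(t)-X_*(t_0))$. By \eqref{crude}, and since $S$ is small, this is a receiver in the sense of \eqref{receiver}, with the $\kappa$ of Lemma \ref{hardy}. An emitter of $\cA^\eps$ crosses the cone of $(t,X_*(t))$ at the distance $|y|+o(1)$, in the direction $n+o(1)$, and at a rescaled time $\varsigma$ such that
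\[
\varsigma-n\cdot x(\varsigma)=s-n\cdot x_*(s)+o(1).
\]
Therefore $W^\eps\circ z^\eps=W^0+o(1)$ uniformly on $\cA^\eps$. Since $|W^0|\lesssim L$ and $\nu(\cA\setminus\cA^\eps)\to0$, Lemma \ref{hardy} gives
\[
\int_\cQ(W^\eps)_+\,dz\ge\int_\cA(W^0)_+\,d\nu-o(1)\ge c\log L-C-o(1).
\]
With \eqref{upper}, we obtain $S\,(c\log L-C)\le2P+2$. The constants $S$, $c$ and $C$ do not depend on $L$. This is a contradiction when $L$ is large.\qed

\end{document}
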